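\documentclass[12pt,a4paper]{article}

\usepackage{amsmath,amssymb}
\usepackage{theorem}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\oK{{\overline K}}
\def\hh{{\hat h}}
\def\cD{{\cal D}}
\def\cZ{{\cal Z}}
\def\Reg{{\rm Reg}}
\def\tr{{\rm tr}\,}
\def\qed{{\hfill $\diamondsuit$}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
{\theorembodyfont{\rmfamily}
\newtheorem{remark}[proposition]{Remark}
}

\title{Heights of independent points on elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The higher-dimensional Lehmer problem asks for a lower bound
$D^{-\kappa}$ on the product of the heights of $r$ independent points
of an elliptic curve, defined over an extension of degree~$D$. The
conjectured exponent is $\kappa = 1$, while Lehmer's inequality for
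each point would only give $\kappa = r$.

We obtain $\kappa < 2r/5 + 21/10$ for all elliptic curves with
non-constant $j$-invariant over function fields, and with non-integral
$j$-invariant over number fields.

We also show that the regulator of any three independent sections of a
complex elliptic surface is at least $c\,(\deg j)^{1/7}$, where $c>0$
is an absolute constant. In particular, $c$ does not depend on the
genus of the base.
\end{abstract}

\section{Introduction}

\subsection{The problem and the results}

Let $E$ be an elliptic curve over a field~$K$, which is either a number
field or the function field of a curve. In the second case we assume
that $j(E)$ is not constant. The elliptic version of Lehmer's problem
asks whether the canonical height of a non-torsion point of degree~$D$
is at least $c/D$.

In 2000 S.~David and M.~Hindry~\cite{DavHin} formulated a much stronger
conjecture. For the powers of~$E$ it says that
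\begin{equation} \label{Eq:conj}
\hh(P_1) \cdots \hh(P_r) \geq c \, D^{-\kappa}
\qquad \mbox{with } \kappa = 1,
\end{equation}
whenever $P_1, \dots, P_r$ are independent over the endomorphism ring
and are defined over a common extension of degree~$D$. Division points
show that no smaller exponent is possible. David and Hindry work over
number fields and prove~(\ref{Eq:conj}), up to a power of $\log D$, in
the case of complex multiplication.

Without complex multiplication the published bounds are much weaker.
We list them up to logarithmic factors. D.~Masser~\cite{Masser} showed
that a number field of degree~$D$ carries $O(D)$ points of height at
most $c/D$, which gives $\kappa = r+2$. For non-integral~$j$ and $r=1$,
M.~Hindry and J.~Silverman~\cite{HinSil2} obtained $\kappa = 2$.
David~\cite{David} lowered this to $15/8$ and proved bounds for the
successive minima that become stronger than $1/D$ beyond the fifth one.
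Over function fields, an explicit bound with $r=1$, $\kappa=2$ is given
in~\cite{Silverman2}.

This paper has two goals. The first one is to bring the exponent down
to about $2/5$ per point. Set $\Lambda = \log 2D$ if $K$ is a number
field and $\Lambda = 1$ if $K$ is a function field, of any
characteristic.

\begin{theorem} \label{Thm:main}
Suppose that $|j(E)|_v > 1$ for some non-archimedean place~$v$ of~$K$.
Let $L/K$ be an extension of degree~$D$.

{\rm (a)} The group $E(L)$ contains at most $C \Lambda^3 D^{6/5}$
points of height at most $c D^{-2/5}$.

{\rm (b)} If $P_1, \dots, P_r \in E(L)$ are linearly independent, then
$$
\hh(P_1) \cdots \hh(P_r) \geq \Reg(P_1, \dots, P_r)
\geq c_r \Lambda^{-6} D^{-\kappa_r},
\qquad
\kappa_r = \frac{2(r+2)(r+6)}{5r+14}.
$$
The positive constants $c$, $C$ depend only on $E/K$, and $c_r$ only on
$E/K$ and~$r$.
\end{theorem}

We have $\kappa_r < 2r/5 + 21/10$ for all~$r$, and $\kappa_r < r$ for
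$r \geq 4$.

The second goal concerns complex elliptic surfaces. Hindry and
Silverman~\cite{HinSil1} proved that the height of a non-torsion
section grows with the degree of the discriminant, but their bound
depends on the genus of the base. For a single section this cannot be
avoided. We show that for three or more sections the regulator grows
with the degree of~$j$ {\em uniformly in the genus}
(Theorem~\ref{Thm:surfaces} below).

We do not prove the conjecture~(\ref{Eq:conj}) for any $r \geq 2$: our
exponents still grow with~$r$.

\subsection{Main definitions}

\subsubsection{Places and heights.}
Function fields are taken over algebraically closed fields of
constants. Fix absolute values $|\cdot|_v$ and weights $n_v$ on~$K$
satisfying the product formula. If $L/K$ has degree~$D$ and $w$ is a
place of~$L$ over~$v$, then $|\cdot|_w$ extends $|\cdot|_v$, and we set
$$
d_w = [L_w:K_v], \qquad n_w = n_v d_w/D.
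$$
The Weil height is $h(y) = \sum_w n_w \log^+ |y|_w$.

\subsubsection{The regulator.}
Let $x$ be a Weierstrass coordinate on~$E$. The canonical height
$\hh(P) = \lim n^{-2} h(x(nP))$ is a quadratic form on $E(\oK)$ that
vanishes only on torsion points. The {\em regulator}
$\Reg(P_1, \dots, P_r)$ is the determinant of the Gram matrix of the
points, with diagonal entries $\hh(P_i)$. The first inequality of
Theorem~\ref{Thm:main}(b) is thus Hadamard's inequality.

\subsubsection{Elliptic surfaces.}
For a complex elliptic surface with non-constant~$j$, we normalize the
weights by $h(j) = 1$. Thus $h(y) = \deg y / \deg j$ for a function~$y$
on any curve lying over the $j$-line. The usual pairing on the
Mordell--Weil lattice is then given by
$\langle P, P \rangle = \deg j \cdot \hh(P)$.

\begin{theorem} \label{Thm:surfaces}
Let $P_1, \dots, P_r$ be independent sections of a complex elliptic
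surface with non-constant~$j$, over a base of any genus. Then
$$
\det \langle P_a, P_b \rangle \geq c_r \, (\deg j)^{r - \kappa'_r},
\qquad
\kappa'_r = \min \left( r, \; \frac{2(r+2)(r+3)}{4r+9}, \;
\kappa_r \right),
$$
where $c_r > 0$ depends only on~$r$. The exponent $r - \kappa'_r$ is
positive for all $r \geq 3$ and equals $1/7$ for $r=3$.
\end{theorem}

\section{Preliminaries}
\label{Sec:Prelim}

Replacing $K$ by a fixed finite extension and $L$ by its compositum
with this extension only affects the constants in
Theorem~\ref{Thm:main}. We therefore assume that $E$ has good or split
multiplicative reduction at every non-archimedean place.

\subsection{Local heights}

Let $B$ be the 1-periodic function equal to $s^2 - s + 1/6$ on $[0,1]$:
\begin{equation} \label{Eq:Fourier}
B(s) = \sum_{k \geq 1} \frac{\cos 2 \pi k s}{\pi^2 k^2}.
\end{equation}
We use N\'eron's local heights $\lambda_w$, multiplied by~2 with
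respect to~\cite[Chapter~VI]{Silverman1}, where the following facts can
be found. For $P \ne 0$ we have
$\hh(P) = \sum_w n_w \lambda_w(P)$, and for every~$w$
\begin{multline} \label{Eq:parallel}
\lambda_w(Q+P) + \lambda_w(Q-P) = 2 \lambda_w(Q) + 2 \lambda_w(P) \\
{} - 2 \log |x(Q) - x(P)|_w + \tfrac13 \log |\Delta|_w,
\end{multline}
where $\Delta$ is the discriminant.

Let $w$ be non-archimedean. If $|j|_w > 1$, then
$E(L_w) = L_w^*/q^\Z$, and the formula
$\xi_w(u) = \log|u|_w / \log|q|_w$ defines a homomorphism
$\xi_w: E(L_w) \to \R/\Z$, canonical up to a sign. We have
$$
\lambda_w(P) =
\begin{cases}
i_w(P) + B(\xi_w(P)) \log|j|_w & \mbox{if } |j|_w > 1, \\
i_w(P) & \mbox{otherwise}.
\end{cases}
$$
Here $i_w(P) \geq 0$, and $i_w(P) = 0$ unless $P$ reduces to the
origin. Set
$$
\beta(P) = \sum_w n_w \, B(\xi_w(P)) \log|j|_w,
$$
the sum being over the non-archimedean places with $|j|_w>1$. This
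number does not depend on the choice of~$L$. Over a function field we
get, for $P \ne 0$,
\begin{equation} \label{Eq:beta}
\hh(P) - \beta(P) = \sum_w n_w \, i_w(P) \geq 0.
\end{equation}

At an archimedean place we use Elkies's smoothing of $\lambda_w$ by the
heat kernel (see~\cite[Chapter~VI]{Lang} and~\cite{BakPet}). For
$0 < t \leq 1$ it gives a continuous even function $\lambda_{w,t}$ on
$E(\C)$, with nonnegative Fourier coefficients, such that
$\lambda_{w,t} \leq \lambda_w + t$ and
$\lambda_{w,t}(0) = O(\log (2/t))$.

An even real function $f$ on an abelian group is {\em positive
definite} if the matrix $(f(P-Q))_{P,Q \in S}$ is positive semidefinite
for every finite subset~$S$.

\begin{lemma} \label{Lem:kernel}
Fix a non-archimedean place $v$ of~$K$ with $|j|_v>1$ and set
$c_0 = n_v \log|j|_v$. For every $0 < \alpha \leq 1$ there is an even
function $f: E(L) \to \R$ with the following properties.

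{\rm (i)} $f(P) \leq \hh(P) + \alpha$ for $P \ne 0$.

{\rm (ii)} The function
$f - c_0 \sum_{w|v} \frac{d_w}{D} \, B \circ \xi_w$ is positive
definite.

{\rm (iii)} Over a function field $f = \beta$ and $f(0) = O(1)$. Over a
number field $f(0) = O(\log(2/\alpha))$. The constants depend only on
$E/K$.
\end{lemma}

\paragraph{Proof.}
Take $f = \beta + \sum n_w \lambda_{w,t}$, the sum being over the
archimedean places, with $t$ a small fixed multiple of~$\alpha$. Every
function $B \circ \xi_w$ is positive definite by~(\ref{Eq:Fourier}),
and so is every $\lambda_{w,t}$. The three properties follow. \qed

\subsection{Gram matrices and lattices}

The next lemma is an instance of the linear programming method for
spherical codes~\cite{DGS}. The cubic polynomial in its proof is of the
kind used by Levenshtein~\cite{Levenshtein}.

\begin{lemma} \label{Lem:Gram}
Let $G$ be a real positive semidefinite $M \times M$ matrix with
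diagonal entries at most~$b$, where $b \geq 1$. Denote by $m_k$ the
average of the $k$th powers of its $M^2$ entries.

{\rm (i)} If $m_1 > 0$ and the off-diagonal entries are at most
$m_1/2$, then $M \leq 2b/m_1$.

{\rm (ii)} If $0 < \sigma \leq 1$, $m_2 \geq \sigma^2$, and the
off-diagonal entries are at most $\sigma/2$, then
$M \leq 4b^3/\sigma^3$.

{\rm (iii)} If $0 < \alpha \leq y \leq 1$, $m_2 \geq 2 \alpha y$, and
the off-diagonal entries lie in $[-y, \alpha]$, then
$M \leq 4b^2/m_2$.
\end{lemma}

\paragraph{Proof.}
By Schur's theorem the entrywise powers of~$G$ are positive
semidefinite, so $m_k \geq 0$ for all~$k$. If a polynomial $\varphi$ is
nonpositive on the off-diagonal entries, then its average over all
entries is at most $\frac1M \max_{[0,b]} \varphi$. We apply this to the
three polynomials
\begin{gather*}
s - m_1/2, \\
(s - \sigma/2)(s + \sigma)^2 =
s^3 + \tfrac32 \sigma s^2 - \tfrac12 \sigma^3, \\
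(s - \alpha)(s+y) = s^2 + (y - \alpha) s - \alpha y.
\end{gather*}
Their averages are at least $m_1/2$, $\sigma^3$, and $m_2/2$, while
their maxima on $[0,b]$ are at most $b$, $4b^3$, and $2b^2$. \qed

\bigskip

Let us call a set $S \subset E(L)$ {\em $\alpha$-small} if
$\hh(P-Q) \leq \alpha$ for all $P,Q \in S$.

\begin{lemma} \label{Lem:lattice}
Let $P_1, \dots, P_r$ be independent. If every $\alpha$-small subset of
the group they generate has at most $M$ elements, then
$$
\Reg(P_1, \dots, P_r) \geq \omega_r^2 \, (\alpha/4)^r M^{-2},
$$
where $\omega_r$ is the volume of the unit ball in~$\R^r$.
\end{lemma}

\paragraph{Proof.}
This is Blichfeldt's argument. Identify the group with
$\Z^r \subset \R^r$. The ellipsoid $\hh \leq \alpha/4$ has volume
$\omega_r (\alpha/4)^{r/2} \Reg^{-1/2}$, and this is the average number
of lattice points in its translates. The lattice points of each
translate form an $\alpha$-small set. \qed

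\section{Counting points of small height}
\label{Sec:counting}

In Section~\ref{Ssec:Inequalities} we state three bounds on the size of
small sets and deduce both theorems from them. The bounds are proved in
Section~\ref{Ssec:ProofIneq}.

\subsection{The inequalities}
\label{Ssec:Inequalities}

With $v$ as in Lemma~\ref{Lem:kernel}, introduce the {\em mean local
degree}
$$
W = \frac1D \sum_{w|v} d_w^2, \qquad 1 \leq W \leq D.
$$
There are constants $c, C > 0$, depending only on $E/K$, such that the
following holds for every $\alpha$-small set $S \subset E(L)$.

\paragraph{Inequality 1.}
If $\alpha = c W^{-2}$, then $|S| \leq C \Lambda W^2$.

\paragraph{Inequality 2.}
If $\alpha = c \, (W/D)^{1/2}$, then
$|S| \leq C \Lambda^3 (D/W)^{3/2}$.

\bigskip

The third inequality concerns one particular curve. Let $K$ be the
field of complex modular functions of level~3, with $h(j)=1$, and let
$E$ be the universal elliptic curve over it (the Hesse pencil). The
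field $K$ is rational and $E$ is semistable. We call this the {\em
modular case}.

\paragraph{Inequality 3.}
In the modular case, suppose that no two distinct points of~$S$ differ
by a torsion point. If $\alpha = c \, (W/D)^{2/3}$, then
$|S| \leq C D/W$.

\bigskip

Inequality~1 is the averaging argument of Hindry and
Silverman~\cite{HinSil1}, and it is strong when $W$ is small. The other
two are strong when $W$ is large. David's work~\cite{David} is the
closest precedent for balancing estimates in this way at a
multiplicative place.

\paragraph{Proof of Theorem~\ref{Thm:main}.}
The points of height at most $\alpha/4$ form an $\alpha$-small set.
Therefore part~(a) follows from Inequality~1 if $W \leq D^{1/5}$ and
from Inequality~2 if $W \geq D^{1/5}$.

For part~(b), Lemma~\ref{Lem:lattice} turns the two inequalities into
$$
\Reg \gg \Lambda^{-2} \, W^{-A}, \qquad
\Reg \gg \Lambda^{-6} \, (W/D)^{A'},
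$$
with $A = 2r+4$ and $A' = r/2+3$. Raise the first bound to the
power~$A'$, the second to the power~$A$, and multiply them. The
quantity $W$ cancels, and we obtain
\begin{equation} \label{Eq:mean}
\Reg \gg \Lambda^{-6} D^{-AA'/(A+A')}.
\end{equation}
The fraction $AA'/(A+A')$ equals $\kappa_r$. \qed

\paragraph{Proof of Theorem~\ref{Thm:surfaces}.}
Let $E/K$ be as in the modular case. Over the compositum of $K$ with
the function field of the base, the generic fiber of the surface is a
quadratic twist of~$E$. Hence the sections can be viewed as points of
$E(L)$, with $D = [L:K] \leq 2 \deg j$. We have
$$
\det \langle P_a, P_b \rangle = (\deg j)^r \, \Reg(P_1, \dots, P_r).
$$
Since $E/K$ is now fixed, all constants depend on~$r$ alone.

Theorem~\ref{Thm:main} gives the exponent~$\kappa_r$. Using
Inequality~3 instead of Inequality~2 we get~(\ref{Eq:mean}) with
$A' = 2r/3+2$, which gives the exponent $2(r+2)(r+3)/(4r+9)$. Finally,
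by Proposition~\ref{Prop:one} below, Lemma~\ref{Lem:lattice} applies
with $M=1$ and $\alpha = 1/(400 \deg j)$, which gives the
exponent~$r$. \qed

\subsection{Proof of the inequalities}
\label{Ssec:ProofIneq}

It is enough to consider a finite nonempty set $S$, with $M$ elements.
Take the function $f$ of Lemma~\ref{Lem:kernel} and form the matrix
$$
G = (f(P-Q))_{P,Q \in S}.
$$
It is positive semidefinite and its off-diagonal entries are at most
$2\alpha$. In all three inequalities $\alpha \geq c D^{-2}$, so the
diagonal entries are at most $b = O(\Lambda)$.

\begin{lemma} \label{Lem:moments}
Let $m$ be the order of the pole of $j$ at~$v$. Then
$$
m_1 \geq \frac{c_0}{6 m^2} \cdot \frac1{W^2},
\qquad
m_2 \geq \frac{c_0^2}{2\pi^4} \cdot \frac{W}{D}.
$$
\end{lemma}

\paragraph{Proof.}
For $w|v$, the image of $\xi_w$ is killed by the integer
$N_w = {\rm ord}_w \, q \leq m d_w$. By~(\ref{Eq:Fourier}),
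$$
\sum_{P,Q \in S} B(\xi_w(P-Q)) =
\sum_{k \geq 1} \frac1{\pi^2 k^2}
\Bigl| \sum_{P \in S} e^{2 \pi i k \xi_w(P)} \Bigr|^2
\geq \frac{M^2}{6 N_w^2},
$$
where we kept only the multiples $k$ of~$N_w$. The numbers $d_w/D$ add
up to~1, so Jensen's inequality gives
$$
m_1 \geq \frac{c_0}{6m^2} \sum_{w|v} \frac{d_w}{D} \, d_w^{-2}
\geq \frac{c_0}{6m^2} \, W^{-2}.
$$

Now let $G_w$ be the matrix with entries $\cos 2\pi \xi_w(P-Q)$. It is
positive semidefinite, of rank at most~2 and trace~$M$. Hence
$\tr G_w^2 \geq M^2/2$. By Lemma~\ref{Lem:kernel}(ii)
and~(\ref{Eq:Fourier}),
$$
G = \frac{c_0}{\pi^2} \sum_{w|v} \frac{d_w}{D} \, G_w + G'
$$
with $G'$ positive semidefinite. A product of two positive semidefinite
matrices has nonnegative trace, so we may drop all cross terms:
$$
m_2 = \frac{\tr G^2}{M^2} \geq
\frac{c_0^2}{2 \pi^4} \sum_{w|v} \frac{d_w^2}{D^2}
= \frac{c_0^2}{2\pi^4} \cdot \frac{W}{D}.
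$$
\qed

\bigskip

We now choose $c$ small enough and go through the three cases.

\paragraph{1.}
If $\alpha = cW^{-2}$, then $2\alpha \leq m_1/2$.
Lemma~\ref{Lem:Gram}(i) gives Inequality~1.

\paragraph{2.}
If $\alpha = c\,(W/D)^{1/2}$, then $\sigma = 4\alpha$ satisfies
$\sigma \leq 1$ and $\sigma^2 \leq m_2$. Lemma~\ref{Lem:Gram}(ii) gives
Inequality~2.

\paragraph{3.}
In the modular case $f = \beta$. By~(\ref{Eq:beta}) and
Proposition~\ref{Prop:twosided} below, the off-diagonal entries lie in
$[-3\sqrt\alpha, \alpha]$. If $\alpha = c\,(W/D)^{2/3}$, then
$3 \sqrt\alpha \leq 1$ and $6\alpha^{3/2} \leq m_2$.
Lemma~\ref{Lem:Gram}(iii) gives Inequality~3.

\bigskip

This completes the proof of Theorem~\ref{Thm:main}. For
Theorem~\ref{Thm:surfaces} it remains to prove
Propositions~\ref{Prop:one} and~\ref{Prop:twosided}.

\section{A relation between isogenous curves}
\label{Sec:Hecke}

In this section we are in the modular case. Choose a model of~$E$ over
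$\C(j)$, so that the Galois group of $\oK/\C(j)$ acts on $E(\oK)$. Let
$P$ be a non-torsion point, let $\cZ$ be the set of all conjugates of
$P$ and of $-P$, and let $N = |\cZ|$. If $P$ comes from a section of an
elliptic surface, then $x(P)$ is a function on its base, and therefore
$N \leq 2 \deg j$.

\begin{proposition} \label{Prop:one}
We have $N \hh(P) \geq 7/1200$.
\end{proposition}

We use Abramovich's theorem~\cite{Abramovich}: a congruence modular
curve of index~$I$ in ${\rm PSL}_2(\Z)$ has gonality at least $7I/800$.
In our normalization, {\bf every non-constant modular function $y$ of
congruence level has height $h(y) \geq 7/800$.}

The plan is to apply to $\cZ$ the Hecke relation satisfied by the
divisors of Siegel functions~\cite{KubLan}. Since $P$ is not torsion,
the relation fails, and its failure produces modular functions of small
height. The relation plays the part of Dobrowolski's
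congruence~\cite{Dobrowolski}. Similar relations characterize Borcherds
products~\cite{HeiMur}, and a Hecke relation is played against the
gonality in~\cite{KenMom}. Functions on the universal curve are
evaluated at torsion points to bound gonalities in~\cite{DerHoe}.

\paragraph{Proof.} \

\noindent
{\bf 1.} Two divisors on~$E$.

For each of the three subgroups $H \subset E$ of order~2, let
$\pi_H: E \to E/H$ be the quotient map and $j_H = j(E/H)$. Choose a
$\C$-automorphism $\tau$ of $\oK$ with $\tau(j) = j_H$. It takes $E$ to
a curve isomorphic to $E/H$, and $\cZ$ to a subset
$\cZ_H \subset E/H$. This subset depends neither on $\tau$ nor on the
isomorphism, because $\cZ$ is symmetric and Galois invariant. Set
$$
\cD^+ = \sum_H \pi_H^* \cZ_H, \qquad \cD^- = [2]^* \cZ + 2 \cZ,
$$
where $2\cZ$ is the divisor $\cZ$ taken twice. Both divisors have
degree $6N$, are symmetric, and are defined over $\C(j)$.

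The functions $j$ and $j_H$ both have degree~3 on $X_0(2)$, so $\tau$
preserves heights. Consequently the points of $\cD^+$ have height
$\hh(P)/2$, while those of $[2]^*\cZ$ and of $\cZ$ have heights
$\hh(P)/4$ and $\hh(P)$. Since $\hh(P)>0$, the two divisors are
disjoint and contain no torsion points. In each of them the heights add
up to $3N\hh(P)$.

Write $\cD^+ - \cD^- = \sum \mu_z \, (z)$. This divisor is pulled back
from the $x$-line, so it is the divisor of a non-constant function
$F \in K(x)$.

\medskip

\noindent
{\bf 2.} The two divisors agree at the poles of~$j$.

Let $w$ be a place of $\oK$ with $|j|_w > 1$. All such places are
conjugate over $\C(j)$, so the symmetric multiset
$X = \xi_w(\cZ) \subset \R/\Z$ does not depend on~$w$. The function
$j_H$ also has a pole at~$w$. Transporting $w$ by~$\tau$, we see that
the multiset $\xi_w(\cZ_H)$, computed on $E/H$, is equal to~$X$ as
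well.

Let $X'$ be the preimage of $X$ under the doubling map of $\R/\Z$. If
$H = \{\pm 1\}$ in the Tate uniformization, then $E/H$ has parameter
$q^2$ and $\xi_w \circ \pi_H = \xi_w$. For the two other subgroups the
parameter is $\pm q^{1/2}$ and $\xi_w \circ \pi_H = 2 \xi_w$. Thus
$\xi_w(\cD^+)$ consists of two copies of $X$ and two copies of~$X'$.
The same is true of $\xi_w(\cD^-)$.

It follows that the terms with $B$ cancel: at {\em every} place~$w$,
and for every point $Q$ outside the two divisors,
$$
\sum_z \mu_z \, \lambda_w(Q-z) = \sum_z \mu_z \, i_w(Q-z).
$$

\medskip

\noindent
{\bf 3.} Normalizing the function~$F$.

By~(\ref{Eq:parallel}) and Step~2, the number
$$
\gamma_w = 2 \log |F(Q)|_w + \sum_z \mu_z \, i_w(Q-z)
$$
does not depend on~$Q$ and vanishes over almost all places of~$K$.

Let $u$ be a place of~$K$. Its residue field is infinite, so we can
choose $Q \in E(K_u)$ such that none of the points $Q-z$ reduces to the
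origin. Hence $\gamma_w = \gamma_u$ is the same for all $w|u$ and
belongs to $2 \log |K^*|_u$.

Next take $Q \in E(\oK)$. By the product formula, and since
$\cD^+ - \cD^-$ is symmetric of degree~0,
$$
\sum_u n_u \gamma_u = \sum_z \mu_z \, \hh(Q-z)
= \sum_z \mu_z \, \hh(z) = 0.
$$
Thus the numbers $\gamma_u/2$ define a divisor of degree~0, with
integer coefficients, on the rational curve $X(3)$. This divisor is
principal. Dividing $F$ by an element of $K^*$, we may assume that all
the $\gamma_w$ vanish. Then
$2\log^+|F(Q)|_w \leq \sum_{z \in \cD^-} i_w(Q-z)$, the points being
counted with multiplicities. By~(\ref{Eq:beta}),
\begin{equation} \label{Eq:hF}
h(F(Q)) \leq \frac12 \sum_{z \in \cD^-}
\bigl( \hh(Q-z) - \beta(Q-z) \bigr).
\end{equation}

\medskip

\noindent
{\bf 4.} Evaluating at torsion points.

Let $p$ be a large prime and $Q$ a point of order~$p$. Then $F(Q)$ is a
modular function of level~$3p$. It is not constant. Indeed, the
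$x$-coordinates of all points of order~$p$ are conjugate over~$K$, so
otherwise $F$ would take the same value at $p^2-1 > 6N$ points.
Therefore $h(F(Q)) \geq 7/800$.

We average~(\ref{Eq:hF}) over the points of order~$p$. For each of them
$\hh(Q-z) = \hh(z)$. The map $\xi_w$ sends $E[p]$ onto $\frac1p\Z/\Z$,
and $\sum_{a \bmod p} B(s + a/p) = B(ps)/p$. Hence
$$
\Bigl| \sum_{Q \in E[p], \; Q \ne 0} \beta(Q-z) \Bigr|
= |\beta(pz) - \beta(z)| \leq \frac13.
$$
We obtain
$$
\frac7{800} \leq \frac32 \, N \hh(P) + \frac{N}{p^2-1},
$$
and it remains to let $p$ tend to infinity. \qed

\bigskip

We can now complement the upper bound~(\ref{Eq:beta}) on $\beta$ by a
lower bound. The argument is the discrepancy estimate of Baker and
Petsche~\cite{BakPet}, whose error term is absorbed by
Proposition~\ref{Prop:one}.

\begin{proposition} \label{Prop:twosided}
Every non-torsion point satisfies $|\beta(P)| \leq 3 \sqrt{\hh(P)}$.
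\end{proposition}

\paragraph{Proof.}
With $X$ as in Step~2, set
$a_k = \frac1N \sum_{s \in X} \cos 2\pi k s$. Since $h(j) = 1$ and $X$
is symmetric,~(\ref{Eq:Fourier}) gives
$$
\beta(P) = \sum_{k \geq 1} \frac{a_k}{\pi^2 k^2},
\qquad
\frac1{N^2} \sum_{z,z' \in \cZ} \beta(z-z')
= \sum_{k \geq 1} \frac{a_k^2}{\pi^2 k^2}.
$$
The pairs $z = z'$ contribute $1/(6N)$ to the second expression.
By~(\ref{Eq:beta}) the other pairs contribute at most
$N^{-2} \sum \hh(z-z') = 2\hh(P)$. Hence, by
Proposition~\ref{Prop:one},
$$
\sum_{k \geq 1} \frac{a_k^2}{\pi^2 k^2}
\leq \Bigl( 2 + \frac{200}7 \Bigr) \hh(P) \leq 31 \, \hh(P).
$$
The Cauchy--Schwarz inequality now gives
$\beta(P)^2 \leq \frac{31}6 \, \hh(P)$. \qed

\begin{remark}
For $r=1$ the exponent~0 in Theorem~\ref{Thm:surfaces} is the best
possible. Start with a non-torsion section $P$ and adjoin a point $Q$
with $nQ = P$. The base change has degree at most $n^2$, so the height
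$\langle Q,Q \rangle$ on the new surface is at most the height
$\langle P,P \rangle$ on the original one. On the other hand, the
degree of $j$ tends to infinity with $n$ by
Proposition~\ref{Prop:one}. Thus $r=2$ is the only rank for which we do
not know whether the regulator must tend to infinity with $\deg j$.
\end{remark}

\end{document}
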